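\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\rmax}{\widetilde{\max}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[A Duistermaat--Heckman theorem without symmetry]
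{A Duistermaat--Heckman theorem for K\"ahler metrics without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let a torus act on a compact K\"ahler manifold $X$ in a holomorphic and Hamiltonian way. Every K\"ahler form $\om$ in the given class, invariant or not, has a complex-valued moment map $\xi$. For every continuous function $F$ that is bounded below we prove that
$$
\inf_\om\int_X F(\xi)\,\om^n=\int \widehat F\,d\nu ,
$$
where $\widehat F$ is the plurisubharmonic envelope of $F$ and $\nu$ is the Duistermaat--Heckman measure. It follows that the gradient of a $C^1$ plurisubharmonic function avoids any given pluripolar set almost everywhere for the Monge--Amp\`ere measure. We also deduce that Wolff's theorem on planar harmonic measure holds in $\C^n$ along the complex lines of any fixed direction.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

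\subsection{Moment maps without symmetry}
Let $(X,\om_0)$ be a compact connected K\"ahler manifold of dimension $n$, with an effective, holomorphic and Hamiltonian action of the torus $T=(S^1)^r$. Thus the action preserves $\om_0=i\,g^0_{j\bar k}\,dz^j\wedge d\bar z^k$ and is generated by the real vector fields $i(v_a-\bar v_a)$, $1\le a\le r$, where each $v_a$ is holomorphic and
$$
\p_{\bar k}\xi^0_a=g^0_{j\bar k}\,v_a^j
$$
for a real $T$-invariant function $\xi^0_a$. We write $dd^c=i\p\bar\p$ and
$$
\cK:=\{\vp\in C^\infty(X;\R):\ \om_\vp:=\om_0+dd^c\vp>0\}.
$$

\begin{definition}
The moment map of $\vp\in\cK$ is the map $\xi^\vp:X\to\C^r$ with components
$$
\xi^\vp_a:=\xi^0_a+v_a\vp .
$$
\end{definition}

The functions $\xi_a^\vp$ are the holomorphy potentials of the fields $v_a$ with respect to $\om_\vp$. They are all real exactly when $\vp$ is $T$-invariant. In that case the measure
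$$
\nu:=(\xi^\vp)_*\,\om_\vp^n
$$
on $\R^r$ does not depend on $\vp$. It is the measure of Duistermaat and Heckman \cite{DH82}.

Without invariance, the distribution of $\xi^\vp$ does depend on $\vp$, and one would like to know what restrictions it obeys. The classical ones are the identities
$$
\int_X p(\xi^\vp)\,\om_\vp^n=\int p\,d\nu
$$
for holomorphic polynomials $p$, which belong to the theory of Futaki-type invariants, see \cite{FM85}. We determine the best lower bound for every continuous test function that is bounded below.

\subsection{Gradients of plurisubharmonic functions}
The local form of this question concerns a plurisubharmonic (psh) function $u$, its complex gradient $\p u=(u_{z_1},\dots,u_{z_n})$, and the Monge--Amp\`ere measure $(dd^cu)^n$ of Bedford and Taylor \cite{BT82}. The gradient of a $C^1$ convex function carries its real Monge--Amp\`ere measure to Lebesgue measure on the image. There is no such formula in the complex case, because $\det(u_{z_j\bar z_k})$ is not the Jacobian of $\p u$.

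Already for $n=1$ the matter is tied to harmonic measure. Jones and Wolff \cite{JW88} used a lower bound for the integral of $\log|\nabla G|$ against $\Delta G$, where $G$ is a Green function, to show that planar harmonic measure has dimension at most one. Wolff \cite{Wol93} then proved that it lives on a set of $\sigma$-finite length. The analogous statement for the Laplacian in $\R^3$ is false \cite{Wol95}. In $\C^n$, Binder and DeMarco \cite{BD03} proved that the equilibrium measure of the filled Julia set of a regular polynomial endomorphism has dimension at most $2n-1$, and they conjectured the same bound in general.

\subsection{Main results}
For a continuous function $F:\C^r\to\R$ that is bounded below, let $\widehat F$ be the largest psh function on $\C^r$ with $\widehat F\le F$. Our main result is the following.

\begin{theorem}[Distribution of the moment map]\label{thm:DH}
Let $X$, $T$ and $\nu$ be as above.
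\begin{enumerate}[\rm(i)]
\item For every $\vp\in\cK$ and every psh function $\Phi$ on $\C^r$,
\begin{equation}\label{eq:DH}
\cF_\Phi(\vp):=\int_X\Phi(\xi^\vp)\,\om_\vp^n\ \ge\ \int\Phi\,d\nu .
\end{equation}
\item For every continuous $F:\C^r\to\R$ that is bounded below,
$$
\inf_{\vp\in\cK}\int_XF(\xi^\vp)\,\om_\vp^n=\int\widehat F\,d\nu .
$$
\end{enumerate}
\end{theorem}

Inequality \eqref{eq:DH} comes from a convexity property of $\cF_\Phi$. Recall that any two points of $\cK$ are joined by a weak geodesic of class $C^1$ \cite{Che00}. For continuous $\Phi$, the functional $\cF_\Phi$ is defined along it by means of the Bedford--Taylor measure.

\begin{theorem}[Convexity]\label{thm:convex}
If $\Phi$ is continuous and psh on $\C^r$, then $\cF_\Phi$ is convex along the weak geodesic between any two points of $\cK$.
\end{theorem}

Taking $X=\PP^n$ in Theorem~\ref{thm:DH}, we obtain a substitute for the real gradient formula.

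\begin{theorem}[Distribution of the gradient]\label{thm:grad}
Let $u\in C^1(U)$ be psh in an open set $U\subset\C^n$. Then
$$
\Phi(\p u)\in L^1_{\loc}\big(U,(dd^cu)^n\big)
$$
for every psh function $\Phi\not\equiv-\infty$ on $\C^n$. In particular, $(dd^cu)^n$ gives no mass to $\{\p u\in P\}$ when $P\subset\C^n$ is pluripolar.
\end{theorem}

Our last result needs no regularity. For a psh function $u\ge0$ in $U$ and $e\in\C^n\setminus\{0\}$, set
$$
\Gamma_e(u):=\Big\{z\in U:\ u(z)=0,\ \ \limsup_{\C\ni\zeta\to0}\frac{u(z+\zeta e)}{|\zeta|}>0\Big\}.
$$

\begin{theorem}[Non-degeneracy in every complex direction]\label{thm:ND}
Let $u\ge0$ be psh in $U$ and let $e\in\C^n\setminus\{0\}$. Then the restriction of $(dd^cu)^n$ to $\{u=0\}$ is carried by $\Gamma_e(u)$. This set meets every complex line parallel to $e$ in a set of $\sigma$-finite length.
\end{theorem}

Theorem~\ref{thm:ND} applies to the equilibrium measure $(dd^cV_K^*)^n$ of any non-pluripolar compact set $K\subset\C^n$, since this measure is carried by $\{V_K^*=0\}$ \cite{BT82}. For $n=1$ we recover Wolff's theorem. The set $\Gamma_e(u)$ also has $\sigma$-finite $\cH^{2n-1}$ measure (Lemma~\ref{lem:size}), so the bound conjectured in \cite{BD03} is a by-product. That bound alone says nothing about lines, as a real hypersurface may be a union of parallel complex lines.

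Two limits should be stated. We do not know of an earlier formulation of Theorems~\ref{thm:DH}--\ref{thm:ND} as conjectures. Moreover, we do not settle whether equilibrium measures for the complex $m$-Hessian operator, $2\le m<n$, have dimension at most $2n-1$. Our argument cannot do so, because Theorem~\ref{thm:ND} fails for these operators, see Appendix~\ref{sec:ex}.

To prove \eqref{eq:DH}, we fill the orbit of $\vp$ under a circle by a disc of potentials that almost solves the homogeneous Monge--Amp\`ere equation. The functional $\cF_\Phi$ is almost subharmonic on the disc, and the potential at the center is invariant. Such families of potentials go back to Semmes \cite{Sem92}, Donaldson \cite{Don99} and Chen \cite{Che00}, and boundary data generated by a rotation were used in \cite{RW15}. The subharmonicity reflects the observation of Bedford and Kalka \cite{BK77} that the complex gradient of a solution is holomorphic along the leaves of its foliation. For part (ii) we realize circular averages by local changes of the metric. We then iterate as in the construction of psh envelopes by analytic martingales \cite{Edg85}, \cite{BS92}.

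Theorem~\ref{thm:DH} is analogous to Weyl's inequalities between eigenvalues and singular values \cite{Wey49}, together with Horn's converse \cite{Hor54}. The closest earlier inequality that we know is the bound of Melin and Sj\"ostrand \cite{MS02} for the determinant of a semiclassical operator by a logarithmic integral of its symbol over a deformed phase space. These results are not used below.

\subsection{Notation}
Repeated indices are summed. The indices $a,b$ run from $1$ to $r$, and $\Phi_a$, $\Phi_{ab}$, $\Phi_{a\bar b}$ are the complex derivatives of a function $\Phi$ on $\C^r$. We write $\Phi^\pm=\max(\pm\Phi,0)$ and $\beta=dd^c|z|^2$, and $\cH^k$ is Hausdorff measure. The Riemannian metric of a K\"ahler form is normalized so that $\beta$ gives the Euclidean metric.

For a smooth vector field $v$ of type $(1,0)$ on $X$ we set
$$
\dv v:=\p_jv^j+v^j\p_j\log\det g^0,\qquad\text{so that}\qquad \int_X\dv v\ \om_0^n=0 .
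$$

By $\rmax(s,t)$ we mean a regularized maximum. It is smooth, convex and nondecreasing in each variable, its two partial derivatives add up to $1$, and it equals $\max(s,t)$ when $|s-t|$ exceeds a prescribed small number. It preserves both plurisubharmonicity and strict plurisubharmonicity.

The value of a constant $C$ may vary within a proof.

\section{Subharmonicity formula}

In this section we compute the Laplacian of $\cF_\Phi$ along approximate solutions of the homogeneous Monge--Amp\`ere equation. We rely on the following existence theorem, see \cite{Gua98}, \cite{Che00} and the account in \cite{Bou12}.

\begin{theorem}\label{thm:dirichlet}
Let $(Y,\Omega_1)$ be a compact connected K\"ahler manifold of dimension $N$ with nonempty smooth boundary, and let $dV\le\Omega_1^N$ be a smooth positive volume form. Then there is a unique $w\in C^\infty(Y)$ such that
$$
\Omega_1+dd^cw>0,\qquad(\Omega_1+dd^cw)^N=dV,\qquad w|_{\p Y}=0 .
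$$
\end{theorem}

Let $D\subset\C$ be a disc or an annulus, let $\gamma$ be a smooth positive area form on $\overline D$, and put $Y=X\times\overline D$. Let $(\vp_\tau)_{\tau\in\p D}$ be a smooth family in $\cK$. Since $\cK$ is convex, a partition of unity extends it to a smooth family in $\cK$ indexed by $\overline D$. We add a large multiple of a strictly subharmonic function of $\tau$ that vanishes on $\p D$. This gives an extension $\psi^1$ for which $\Omega_1:=\om_0+dd^c\psi^1$ is a K\"ahler form on $Y$.

By Theorem~\ref{thm:dirichlet}, for every small $\e>0$ there is a unique $\psi\in C^\infty(Y)$ with
\begin{equation}\label{eq:MA}
\Omega:=\om_0+dd^c\psi>0,\qquad\Omega^{n+1}=\e\,\om_0^n\wedge\gamma,\qquad\psi(\cdot,\tau)=\vp_\tau\ \text{ for }\tau\in\p D .
\end{equation}
Each slice $\psi_\tau:=\psi(\cdot,\tau)$ belongs to $\cK$.

We write $\Omega=i\,g_{j\bar k}\,dz^j\wedge d\bar z^k$, where the coordinates now include $\tau$, and $\Delta=g^{j\bar k}\p_j\p_{\bar k}$. We regard $v_a$ as a vector field on $Y$ tangent to the fibers $X\times\{\tau\}$, and set $\xi_a:=\xi_a^0+v_a\psi$. Then $\xi=\xi^{\psi_\tau}$ on each fiber and, because $v_a$ is holomorphic,
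\begin{equation}\label{eq:dbar}
\p_{\bar k}\xi_a=g_{j\bar k}\,v_a^j\quad\text{on }Y .
\end{equation}

\begin{lemma}\label{lem:bound}
We have $\Delta\xi_a=\dv v_a$. Moreover, $|\xi|\le C$ on $Y$ for all small $\e$, with $C$ independent of $\e$.
\end{lemma}

\begin{proof}
By \eqref{eq:dbar} and the K\"ahler condition,
$$
\Delta\xi_a=g^{j\bar k}\p_j\big(g_{l\bar k}v_a^l\big)=\p_lv_a^l+v_a^l\,\p_l\log\det g .
$$
By \eqref{eq:MA}, the ratio $\det g/\det g^0$ depends only on $\tau$. This gives the first claim.

Let $w=\psi-\psi^1$. Since $\psi$ is subharmonic in $\tau$, it is at most the maximum of its boundary values, so $w\le C$. The inequality between the arithmetic and geometric means gives $\tr_\Omega\Omega_1\ge c\,\e^{-1/(n+1)}$. Hence, for small $\e$,
$$
\Delta w=n+1-\tr_\Omega\Omega_1\le-1 .
$$
Put $C_0=\max_a\max_X|\dv v_a|$. For each real $\theta$ we then have $\Delta\big(\re(e^{i\theta}\xi_a)-C_0w\big)\ge0$. On $\p Y$ we have $w=0$ and $\xi=\xi^{\vp_\tau}$, which does not depend on $\e$. The maximum principle yields $\re(e^{i\theta}\xi_a)\le C$.
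\end{proof}

\begin{proposition}\label{prop:subh}
Let $\Phi$ be smooth and psh on $\C^r$, and let $f(\tau)=\cF_\Phi(\psi_\tau)$. Then
$$
dd^cf\ge-C\e\,\gamma\quad\text{in }D
$$
for all small $\e$, with $C$ independent of $\e$.
\end{proposition}

\begin{proof}
All derivatives of $\Phi$ are evaluated at $\xi$. Set
$$
Q:=\Phi_{a\bar b}\,g^{j\bar k}\,\p_j\xi_a\,\overline{\p_k\xi_b}\ \ge0,\qquad
N:=\Phi_{a\bar b}\,g_{j\bar k}\,v_a^j\,\overline{v_b^k}.
$$
By \eqref{eq:dbar}, we have $g^{j\bar k}\p_{\bar k}\xi_a=v_a^j$ and $\Phi_{a\bar b}\,v_a\bar\xi_b=N$. The chain rule and Lemma~\ref{lem:bound} therefore give
$$
\Delta\big(\Phi(\xi)\big)=2\re\big(\Phi_a\dv v_a+\Phi_{ab}\,v_a\xi_b\big)+Q+N .
$$
On the other hand, on each fiber,
$$
\dv(\Phi_av_a)=\Phi_a\dv v_a+\Phi_{ab}\,v_a\xi_b+N .
$$
Combining the two identities, we get
\begin{equation}\label{eq:key}
\Delta\big(\Phi(\xi)\big)=2\re\dv(\Phi_av_a)+Q-N .
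\end{equation}
Since $\xi$ is bounded and the $v_a$ are tangent to the fibers, $N\le C\tr_{\om_0}\om_{\psi_\tau}$. We integrate \eqref{eq:key} over a fiber against $\om_0^n$ and find
$$
\int_{X\times\{\tau\}}\Delta\big(\Phi(\xi)\big)\,\om_0^n\ \ge\ -C\int_X\om_{\psi_\tau}\wedge\om_0^{n-1}=-C\int_X\om_0^n .
$$
Let $\pi_*$ denote integration along the fibers. Then $f=\pi_*(\Phi(\xi)\,\Omega^n)$. As $\Omega$ is closed, \eqref{eq:MA} gives
\begin{align*}
dd^cf=\pi_*\big(dd^c(\Phi(\xi))\wedge\Omega^n\big)
&=\frac1{n+1}\,\pi_*\big(\Delta(\Phi(\xi))\,\Omega^{n+1}\big)\\
&=\frac{\e}{n+1}\Big(\int_{X\times\{\tau\}}\Delta\big(\Phi(\xi)\big)\,\om_0^n\Big)\gamma\ \ge\ -C\e\,\gamma .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Take $D=\{0<\log|\tau|<1\}$ and $\gamma=i|\tau|^{-2}d\tau\wedge d\bar\tau$, and place the two given potentials on the two boundary circles. By uniqueness, $\psi_\tau$ depends only on $t=\log|\tau|$. By Chen's theorem \cite{Che00}, the solutions of \eqref{eq:MA} converge in $C^1(Y)$ to the weak geodesic as $\e\to0$. Thus, for each $t$, the maps $\xi^{\psi_\tau}$ converge uniformly and the measures $\om_{\psi_\tau}^n$ converge weakly.

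If $\Phi$ is smooth, Proposition~\ref{prop:subh} says that $f+C\e t^2$ is convex in $t$, and we let $\e\to0$. A continuous psh function is a locally uniform limit of smooth ones, which gives the general case.
\end{proof}

\section{Comparison with invariant metrics}

In this section we prove the first part of Theorem~\ref{thm:DH}. For completeness we first recall why $\nu$ is well defined.

\begin{lemma}\label{lem:inv}
If $\vp\in\cK$ is $T$-invariant, then $(\xi^\vp)_*\om_\vp^n=(\xi^0)_*\om_0^n$.
\end{lemma}

\begin{proof}
Let $F\in C^\infty(\R^r)$, and let $\Delta_t$ be the complex Laplacian of $\om_{t\vp}$, $0\le t\le1$. The maps $\xi^{t\vp}$ are real, and
$$
\frac d{dt}\int_XF(\xi^{t\vp})\,\om_{t\vp}^n=\int_X\Big(\frac{\p F}{\p x_a}(\xi^{t\vp})\,v_a\vp+F(\xi^{t\vp})\,\Delta_t\vp\Big)\om_{t\vp}^n .
$$
We integrate the last term by parts and use the analogue of \eqref{eq:dbar} on $X$. The two terms cancel.
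\end{proof}

The next lemma makes a potential invariant under one more circle, at an arbitrarily small cost.

\begin{lemma}\label{lem:circle}
Let $\Phi$ be smooth and psh, $1\le a\le r$ and $\eta>0$. Suppose that $\vp\in\cK$ is invariant under the first $a-1$ factors of $T$. Then there is $\vp'\in\cK$, invariant under the first $a$ factors, with
$$
\cF_\Phi(\vp')\le\cF_\Phi(\vp)+\eta .
$$
\end{lemma}

\begin{proof}
Write $\tau\cdot x$, $|\tau|=1$, for the action of the $a$-th factor. We solve \eqref{eq:MA} on the unit disc with $\gamma=dd^c|\tau|^2$ and $\vp_\tau(x)=\vp(\tau\cdot x)$.

The equation and the boundary data are preserved by the first $a-1$ factors of $T$, and by the maps $(x,\tau)\mapsto(e^{i\theta}\cdot x,e^{-i\theta}\tau)$. By uniqueness, so is $\psi$. Hence the central slice $\vp':=\psi(\cdot,0)$ is invariant under the first $a$ factors.

Since $T$ preserves $\om_0$, $\xi^0$ and the fields $v_b$, we have $\cF_\Phi(\vp_\tau)=\cF_\Phi(\vp)$ for $|\tau|=1$. By Proposition~\ref{prop:subh}, the function $\cF_\Phi(\psi_\tau)+C\e|\tau|^2$ is subharmonic. Therefore $\cF_\Phi(\vp')\le\cF_\Phi(\vp)+C\e$, and it remains to take $\e$ small.
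\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DH}\,(i)]
Suppose first that $\Phi$ is smooth. Applying Lemma~\ref{lem:circle} for $a=1,\dots,r$, we obtain a $T$-invariant $\vp'\in\cK$ with $\cF_\Phi(\vp')\le\cF_\Phi(\vp)+r\eta$. By Lemma~\ref{lem:inv}, $\cF_\Phi(\vp')=\int\Phi\,d\nu$, and we let $\eta\to0$. A general psh function on $\C^r$ is a decreasing limit of smooth ones, so \eqref{eq:DH} follows by monotone convergence.
\end{proof}

\begin{remark}
Suppose that $\Phi$ is continuous and that $\Phi-c|\zeta|^2$ is psh for some $c>0$. Then $\Phi-2c|\im\zeta|^2$ is psh as well, and \eqref{eq:DH} improves to
$$
\cF_\Phi(\vp)\ge\int\Phi\,d\nu+2c\int_X|\im\xi^\vp|^2\,\om_\vp^n .
$$
In this case equality holds in \eqref{eq:DH} only for invariant $\vp$.
\end{remark}

\section{Optimality of the plurisubharmonic envelope}

This section completes the proof of Theorem~\ref{thm:DH}. We concentrate a fixed fraction of the volume of a small ball near its center, in such a way that the moment map is spread there in a prescribed circular pattern.

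Let $X_0$ be the set of points at which $v_1,\dots,v_r$ are linearly independent over $\C$. The action is effective, so these vectors are independent over $\R$ at some point. Their Hermitian Gram matrix $(v_a\xi^0_b)$ is real, because $\xi^0$ is real and invariant. Hence they are independent over $\C$ at that point. It follows that $r\le n$ and that $X\setminus X_0$ is a proper analytic subset, which has zero volume.

Fix a smooth radial psh function $\ell$ on $\C^n$ with $\ell(w)=\log|w|^2$ for $|w|\ge1$. Let $\sigma$ be the image of $(dd^c\ell)^n$ under $\p\ell$, normalized to have mass one. This measure has compact support and is unitarily invariant. It is not the Dirac mass $\de_0$, since $(dd^c\ell)^n$ vanishes almost everywhere on $\{\p\ell=0\}$.

\begin{lemma}\label{lem:bubble}
There is $\theta=\theta(n)\in(0,1]$ with the following property. Let $\vp\in\cK$, $x\in X_0$, and let $\Lambda:\C^n\to\C^r$ be linear and surjective. Let $B_\de$ be the geodesic ball of $\om_\vp$ with center $x$ and radius $\de$. Then, for small $\de$, there are $\vp_\de\in\cK$ such that $\vp_\de-\vp$ has compact support in $B_\de$, the maps $\xi^{\vp_\de}$ are uniformly bounded, and
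$$
\frac{\big(\xi^{\vp_\de}-\xi^\vp(x)\big)_*\big(\om_{\vp_\de}^n|_{B_\de}\big)}{\int_{B_\de}\om_\vp^n}\ \longrightarrow\ (1-\theta)\,\de_0+\theta\,\Lambda_*\sigma
$$
weakly as $\de\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We construct $\vp_\de$. Choose holomorphic coordinates $z$ centered at $x$ in which $\om_\vp(x)=\beta$. Let $\eta$ be a smooth function with compact support in $\{|y|<1/2\}\subset\C^n$ that equals $1$ near $\{|y|\le1/4\}$. Fix $c=c(n)>0$ so small that
$$
\chi_0(y):=2c\,\eta(y)\log|y|^2\quad\text{satisfies}\quad dd^c\chi_0\ge-\beta/2 .
$$
Define $V(z):\C^n\to\C^r$ by $(V(z)p)_a=v_a^j(z)p_j$. Both $V(0)$ and $\Lambda$ are surjective, so there is an invertible matrix $A$ with $c\,V(0)A^{\mathsf T}=\Lambda$.

On $\{0<|y|<1/4\}$ we replace $\chi_0$ by $\rmax(\chi_0,\,c\log|Ay|^2-M)$, where $M$ is so large that nothing changes near $|y|=1/4$. The new function equals $c\log|Ay|^2-M$ near the origin. For small $\de$ we replace it on $\{|Ay|<\de\}$ by
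$$
c\,\ell(Ay/\de)+c\log\de^2-M .
$$
The result $\chi_\de$ is smooth, has compact support in $\{|y|<1/2\}$, and satisfies
$$
dd^c\chi_\de\ge-\beta/2,\qquad|\p\chi_\de(y)|\le\frac{C}{\max(|y|,\de)} .
$$
We set $\vp_\de=\vp+\de^2\chi_\de(z/\de)$. In the variable $y=z/\de$,
$$
\de^{-2}\om_{\vp_\de}=\beta_\de+dd^c\chi_\de,\qquad
\xi^{\vp_\de}-\xi^\vp(x)=\de\,V(\de y)\,\p\chi_\de(y)+O(\de),
$$
where $\beta_\de\to\beta$ uniformly. Hence, for small $\de$, we have $\vp_\de\in\cK$, and $\xi^{\vp_\de}$ is uniformly bounded.

\medskip\noindent\emph{Step 2.} We compute the limit. Let $m_\de=(\beta_\de+dd^c\chi_\de)^n$ on the rescaled ball $\de^{-1}B_\de$. By Stokes' theorem its total mass is $\de^{-2n}\int_{B_\de}\om_\vp^n$, which tends to $\int_{\{|y|<1\}}\beta^n$. We fix a small $\rho>0$ and consider three regions.

On $\{|Ay|<\de\}$ we use the variable $w=Ay/\de$. There $m_\de$ converges uniformly to $c^n(dd^c\ell)^n$, and $\xi^{\vp_\de}-\xi^\vp(x)$ converges uniformly to $\Lambda\,\p\ell(w)$.

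On $\{\de\le|Ay|<\rho\}$ we have $(dd^c\chi_\de)^n=0$ and $|dd^c\chi_\de|\le C|y|^{-2}$. So the density of $m_\de$ is at most $C|y|^{2-2n}$, and this region has mass at most $C\rho^2$.

On the remaining region, $\xi^{\vp_\de}-\xi^\vp(x)=O(\de/\rho)$.

Letting $\de\to0$ and then $\rho\to0$, we obtain the claim with
\begin{equation*}
\theta=c^n\int_{\C^n}(dd^c\ell)^n\Big/\int_{\{|y|<1\}}\beta^n .\qedhere
\end{equation*}
\end{proof}

Let $G:\C^r\to\R$ be upper semicontinuous and bounded below. We define
$$
I(G):=\inf_{\vp\in\cK}\int_XG(\xi^\vp)\,\om_\vp^n
$$
and
$$
SG(\zeta):=(1-\theta)\,G(\zeta)+\theta\,\inf_\Lambda\int G(\zeta+\Lambda w)\,d\sigma(w),
$$
where $\Lambda$ ranges over the surjective linear maps $\C^n\to\C^r$. By Fatou's lemma, $SG$ is upper semicontinuous. Letting $\Lambda\to0$, we see that $\inf G\le SG\le G$.

\begin{lemma}\label{lem:step}
We have $I(G)\le I(SG)$.
\end{lemma}

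\begin{proof}
Fix $\vp\in\cK$ and $\eta>0$. Let $x\in X_0$ be a Lebesgue point of the bounded function $SG(\xi^\vp)$, and choose $\Lambda$ that attains $SG(\xi^\vp(x))$ up to $\eta/2$. Since $G$ is upper semicontinuous, Lemma~\ref{lem:bubble} gives
$$
\int_{B_\de}G(\xi^{\vp_\de})\,\om_{\vp_\de}^n\le\int_{B_\de}\big(SG(\xi^\vp)+\eta\big)\,\om_\vp^n
$$
for all small $\de$. By Vitali's covering theorem, finitely many disjoint balls with this property cover $X$ up to a set of volume at most $\eta$. Modifying $\vp$ in all of them, we get
$$
I(G)\le\int_XSG(\xi^\vp)\,\om_\vp^n+C\eta ,
$$
where $C$ depends on $\vp$ and $G$ but not on $\eta$. We let $\eta\to0$ and then take the infimum over $\vp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DH}\,(ii)]
Part (i), applied to $\widehat F$, gives $I(F)\ge\int\widehat F\,d\nu$.

For the converse, let $G$ be the decreasing limit of the functions $S^kF$. It is upper semicontinuous, and $\inf F\le G\le F$. By Lemma~\ref{lem:step} and the choice $\vp=0$,
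$$
I(F)\le I(S^kF)\le\int S^kF\,d\nu\ \longrightarrow\ \int G\,d\nu .
$$
It is thus enough to show that $G$ is psh, since then $G\le\widehat F$.

Passing to the limit in the definition of $S^{k+1}F$, we find
$$
G(\zeta)\le\int G(\zeta+\Lambda w)\,d\sigma(w)
$$
for every surjective $\Lambda$. Such maps are dense, so by upper semicontinuity this holds for every linear $\Lambda$. In particular, the restriction $g(t)=G(\zeta+tb)$ of $G$ to a complex line satisfies
\begin{equation}\label{eq:submean}
g(t)\le\int g(t+sw_1)\,d\sigma(w),\qquad t\in\C,\ s>0 .
\end{equation}
The distribution of $w_1$ under $\sigma$ is rotation invariant and differs from $\de_0$.

If $g$ were not subharmonic, there would be a closed disc and a harmonic polynomial $h$ such that $g-h\le0$ on the boundary of the disc, while $g-h$ has a positive maximum inside. Let $t$ be a maximum point farthest from the center. The function $g-h$ also satisfies \eqref{eq:submean}. Hence, for small $s$, the point $t+sw_1$ is a maximum point for $\sigma$-almost every $w$. By rotation invariance, some of these points are farther from the center than $t$. This contradiction completes the proof.
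\end{proof}

\section{Gradient estimates}

In the rest of the paper we work in $\C^n$. In this section we localize \eqref{eq:DH} and prove Theorem~\ref{thm:grad}.

We use $X=\PP^n$ with affine coordinates $w$, the form $\om_0=dd^c\log(1+|w|^2)$, and the fields $v_a=w_a\p_{w_a}$, $1\le a\le n$ (no summation). Then $\xi_a^0=|w_a|^2/(1+|w|^2)$, and $\nu$ is a constant multiple of Lebesgue measure on the simplex $\{x\in\R^n:x_a\ge0,\ \sum x_a\le1\}$. We begin with a standard fact.

\begin{lemma}\label{lem:real}
A psh function $\Phi\not\equiv-\infty$ on $\C^k$ is locally integrable on $\R^k$.
\end{lemma}

\begin{proof}
Choose $\zeta$ with $\Phi(\zeta)>-\infty$ and $\im\zeta_j>0$ for all $j$. Let $R>|\zeta|$, and let $H$ be the upper half of the disc of radius $2R$ centered at $0$. We may assume that $\Phi\le0$ on $\overline H^{\,k}$. On $[-R,R]$, the harmonic measure of $H$ at $\zeta_j$ dominates a positive multiple of Lebesgue measure. Using this in one variable at a time, we get $\Phi(\zeta)\le c\int_{[-R,R]^k}\Phi$ with $c>0$.
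\end{proof}

In the next estimate only the derivatives that enter $\Phi$ need to be bounded. For $1\le k\le n$ we write $\p'u=(u_{z_1},\dots,u_{z_k})$.

\begin{proposition}\label{prop:local}
Let $U\subset\C^n$ be open, $K\subset U$ compact, $M>0$, and let $\Phi\not\equiv-\infty$ be psh on $\C^k$. There is $C=C(U,K,M,\Phi)$ such that
$$
\int_K\Phi^-(\p'u)\,(dd^cu)^n\le C
$$
for every smooth psh function $u$ in $U$ with $|u|\le M$ and $|\p'u|\le M$.
\end{proposition}

\begin{proof}
It suffices to prove the bound in a neighborhood, independent of $u$, of a given point of $K$. We may assume that $u$ is strictly psh. Indeed, $\Phi^-$ is lower semicontinuous, so we can replace $u$ by $u+\de|z|^2$ and use Fatou's lemma.

Near the given point we use the coordinates $w=(e^{z_1},\dots,e^{z_n})$, in which $v_a=\p_{z_a}$. We regard $u$ as a function on a neighborhood of a ball $\{|w-w_0|\le2\rho\}$. Put
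$$
q(w)=\log(1+|w-w_0|^2),\qquad b_1=\log(1+\rho^2),\qquad b_2=\log(1+4\rho^2),
$$
and $\kappa=(b_2-b_1)/(4M)$. Define
$$
\tilde u=\rmax\Big(\kappa u+\frac{b_1+b_2}2,\ q\Big)\quad\text{on }\{|w-w_0|<2\rho\},\qquad\tilde u=q\quad\text{elsewhere},
$$
where $\rmax(s,t)=\max(s,t)$ for $|s-t|\ge(b_2-b_1)/8$. Then $\tilde u$ is smooth and strictly psh, and it differs from $\kappa u$ by a constant on $B=\{|w-w_0|<\rho\}$.

The form $dd^cq$ is the pullback of $\om_0$ by an automorphism of $\PP^n$. Hence $\vp=\tilde u-\log(1+|w|^2)$ extends to an element of $\cK$, with $\xi_a^\vp=v_a\tilde u$. Let $\xi'$ consist of the first $k$ components of $\xi^\vp$. At each point, $v_a\tilde u$ equals $v_aq$ or a convex combination of $\kappa\,v_au$ and $v_aq$. Thus $|\xi'|\le C$ on $\PP^n$. Moreover, $\xi'=\kappa\,\p'u$ on $B$.

We apply \eqref{eq:DH} to the psh function $\zeta\mapsto\Phi(\zeta_1/\kappa,\dots,\zeta_k/\kappa)$ and obtain
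$$
\kappa^n\int_B\Phi^-(\p'u)\,(dd^cu)^n\le\int_{\PP^n}\Phi^+(\xi'/\kappa)\,\om_\vp^n-\int\Phi(x_1/\kappa,\dots,x_k/\kappa)\,d\nu(x).
$$
The first term on the right is bounded because $\xi'$ is bounded and the total volume is fixed. The second is finite by Lemma~\ref{lem:real}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
The function $\Phi^+(\p u)$ is locally bounded, so only $\Phi^-(\p u)$ matters. Let $u_\de$ be the standard mollifications of $u$. Then $u_\de\to u$ in $C^1_{\loc}$, and $(dd^cu_\de)^n\to(dd^cu)^n$ weakly \cite{BT82}. Let $\chi\in C_c(U)$ with $0\le\chi\le1$, and let $\Psi$ be continuous with $0\le\Psi\le\Phi^-$. Proposition~\ref{prop:local}, applied with $k=n$ on a relatively compact neighborhood of the support of $\chi$, gives
$$
\int\chi\,\Psi(\p u)\,(dd^cu)^n=\lim_{\de\to0}\int\chi\,\Psi(\p u_\de)\,(dd^cu_\de)^n\le C,
$$
with $C$ independent of $\Psi$. Since $\Phi^-$ is an increasing limit of such functions $\Psi$, the integrability follows. The last assertion holds because a pluripolar set is contained in $\{\Phi=-\infty\}$ for some psh function $\Phi\not\equiv-\infty$ on $\C^n$ (Josefson's theorem, see \cite{GZ17}).
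\end{proof}

\section{Non-degeneracy}

In this last section we prove Theorem~\ref{thm:ND}. We use two standard facts about locally bounded psh functions, see \cite{BT82} and \cite[Chapter 3]{GZ17}. First, Monge--Amp\`ere measures converge weakly along decreasing sequences with a locally bounded limit. Second, $(dd^c\max(u,W))^n\ge\mathbf 1_{\{u\ge W\}}(dd^cu)^n$. In particular,
\begin{equation}\label{eq:contact}
(dd^cW)^n\ge\mathbf 1_{\{u=W\}}\,(dd^cu)^n\qquad\text{if }u\le W .
\end{equation}

We first estimate the size of the set of points of non-degenerate growth.

\begin{lemma}\label{lem:size}
Let $h\ge0$ be subharmonic in an open subset of $\R^N$. Then the set of points $x$ with $h(x)=0$ and $\limsup_{y\to x}h(y)/|y-x|>0$ has $\sigma$-finite $\cH^{N-1}$ measure.
\end{lemma}

\begin{proof}
Let $\mu$ be the Riesz measure of $h$. If $h(x)=0$, then the Poisson inequality and Jensen's formula give, for small $s$,
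$$
\sup_{B_s(x)}h\le\frac C{s^{N-1}}\int_{\p B_{2s}(x)}h\le C\int_0^{2s}\frac{\mu(B_t(x))}{t^{N-1}}\,dt .
$$
Hence $\limsup_{t\to0}t^{1-N}\mu(B_t(x))>0$ at the points in question. For each $j\ge1$, the set where this upper limit exceeds $1/j$ has locally finite $\cH^{N-1}$ measure \cite[Theorem 6.9]{Mat95}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ND}]
The assertion about lines follows from Lemma~\ref{lem:size} with $N=2$, applied to the restriction of $u$ to each line. For the first assertion we may assume, after a linear change of coordinates, that $e=(1,0,\dots,0)$. The function
$$
m(z,s):=\max_{|\zeta|\le s}u(z+\zeta e)
$$
is upper semicontinuous in $z$ and nondecreasing in $s$. So
$$
Z:=\{u=0\}\setminus\Gamma_e(u)=\{z:\ 2^jm(z,2^{-j})\to0\ \text{as }j\to\infty\}
$$
is a Borel set, and we must show that it has zero measure for $(dd^cu)^n$. By Egorov's theorem and inner regularity, it is enough to prove this for a compact set $E\subset Z$ on which $m(z,s)/s\to0$ uniformly.

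\medskip\noindent\emph{Step 1.} We construct a psh function that touches $u$ from above on $E$. Let $E_s$ be the open $s$-neighborhood of $E$, and fix $\rho>0$ with $E_{4\rho}\Subset U$. Fix $M\ge1$ such that
$$
u<M\rho/2\ \text{ in }E_{4\rho},\qquad m(z,s)\le Ms\ \text{ for }z\in E,\ 0\le s\le\rho .
$$
Given $0<\e<1/2$, choose $s_0\in(0,\rho/2)$ with $m(z,s)\le\e s$ for $z\in E$ and $s\le s_0$. Set
$$
p(s):=2\e s+2M\,(s-s_0/2)^+ .
$$
Then $p(s)\ge(M+2\e)s$ for $s\ge s_0$, and therefore
\begin{equation}\label{eq:gap}
m(z,s)\le p(s)-\e s\qquad\text{for }z\in E,\ 0\le s\le\rho .
\end{equation}
We define the sup-convolution in the direction $e$ by
$$
W(z):=\max_{|\zeta|\le\rho}\big(u(z+\zeta e)-p(|\zeta|)\big),\qquad z\in E_{3\rho}.
$$
It is upper semicontinuous and is a supremum of psh functions, hence it is psh. Clearly $u\le W\le M\rho/2$. By \eqref{eq:gap}, $W=u=0$ on $E$.

\medskip\noindent\emph{Step 2.} We claim that, in the sense of distributions,
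\begin{equation}\label{eq:lip}
|W_{z_1}|\le2M\ \text{ in }E_{3\rho},\qquad|W_{z_1}|\le\e\ \text{ in a neighborhood $O$ of }E .
\end{equation}
Let $\zeta$ be a maximizer in the definition of $W(z)$. Since $W\ge0$,
\begin{equation}\label{eq:maximizer}
p(|\zeta|)\le u(z+\zeta e),
\end{equation}
which forces $|\zeta|<\rho/2$. For small $h\in\C$ we may then use $\zeta-h$ as a competitor at $z+he$. This gives
\begin{equation}\label{eq:shift}
W(z+he)\ge W(z)+p(|\zeta|)-p(|\zeta-h|).
\end{equation}
As $p$ is $3M$-Lipschitz, $W$ is locally $3M$-Lipschitz in the variable $z_1$. The first bound in \eqref{eq:lip} follows, because $|W_{z_1}|$ is half the length of the real gradient in $z_1$.

The pairs $(z,\zeta)$ with $z\in\overline{E_\rho}$ and $s_0/4\le|\zeta|\le\rho$ that satisfy \eqref{eq:maximizer} form a compact set. By \eqref{eq:gap}, its projection to the first factor does not meet $E$. So there is an open set $O$, with $E\subset O\subset E_\rho$, on which every maximizer has $|\zeta|<s_0/4$. Since $p$ has slope $2\e$ on $[0,s_0/2]$, inequality \eqref{eq:shift} shows that $W$ is locally $2\e$-Lipschitz in $z_1$ on $O$. This proves \eqref{eq:lip}.

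\medskip\noindent\emph{Step 3.} Let $O'$ be open with $E\subset O'\Subset O$, and let $W_\de$ be the standard mollifications of $W$, which decrease to $W$. For small $\de$ we have $|W_\de|\le M\rho/2$ and $|(W_\de)_{z_1}|\le2M$ in $E_{2\rho}$, and $|(W_\de)_{z_1}|\le\e$ in $O'$. We apply Proposition~\ref{prop:local} on $E_{2\rho}$ with $K=\overline{E_\rho}$, $k=1$ and $\Phi(\zeta)=\log|\zeta|$. It gives
$$
\log(1/\e)\int_{O'}(dd^cW_\de)^n\le C,
$$
where $C$ depends on $E$, $\rho$ and $M$, but not on $\e$ or $\de$. By \eqref{eq:contact} and weak convergence,
$$
\int_E(dd^cu)^n\le\int_{O'}(dd^cW)^n\le\liminf_{\de\to0}\int_{O'}(dd^cW_\de)^n\le\frac C{\log(1/\e)} .
$$
Letting $\e\to0$, we conclude that $E$ has measure zero.
\end{proof}

\appendix
\section{Examples}\label{sec:ex}

\begin{example}
On $\PP^1$ let $\om_\vp=dd^c\log(1+|w-b|^2)$, $b\ne0$. Then the image of $\xi^\vp$ is a solid ellipse with foci $0$ and $1$, while $\nu$ is uniform on the segment between the foci.
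\end{example}

\begin{proof}
Let $(x_1,x_2,x_3)\in S^2$ be the stereographic image of $w-b$. Then
$$
\xi^\vp=\frac{w\,\overline{(w-b)}}{1+|w-b|^2}=\frac{1+x_3}2+\frac b2\,(x_1-ix_2).
$$
The image is the solid ellipse with center $1/2$, horizontal semi-axis $\frac12\sqrt{1+|b|^2}$ and vertical semi-axis $\frac12|b|$.
\end{proof}

\begin{example}
In Theorem~\ref{thm:ND}, length cannot be replaced by $\cH^s$ with $s<1$. If $n\ge2$, the exceptional null set cannot be chosen independently of $e$.
\end{example}

\begin{proof}
For $u=\log^+|z|$, the measure $(dd^cu)^n$ is a multiple of surface measure on the unit sphere. By the coarea formula, a set of full measure meets many lines parallel to $e$ in sets of positive length. If $|z|=1$ and $e$ is a complex tangent direction at $z$, then $u(z+\zeta e)=O(|\zeta|^2)$, so $z\notin\Gamma_e(u)$.
\end{proof}

\begin{example}
Let $1\le m<n$. Theorems~\ref{thm:grad} and~\ref{thm:ND} fail if $(dd^cu)^n$ is replaced by the complex Hessian measure $(dd^cu)^m\wedge\beta^{n-m}$.
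\end{example}

\begin{proof}
Write $z''=(z_2,\dots,z_n)$. The function $|z''|^2$ has a positive Hessian measure, and its gradient lies in a complex hyperplane. By Stokes' theorem, the Hessian measure of $u=(|z''|^2-1)^+$ charges the cylinder $\{|z''|=1\}$. But $u$ does not depend on $z_1$, so $\Gamma_e(u)$ is empty for $e=(1,0,\dots,0)$.
\end{proof}

\end{document}
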